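\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lm}[dfn]{Lemma}
\newtheorem{crl}[dfn]{Corollary}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\dS}{d\mathbb{S}}
\newcommand{\pt}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\title{Dual metrics on arbitrary convex boundaries\\ of hyperbolic 3-manifolds}
\author{Claude}
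\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a compact oriented 3-manifold $M$ whose interior carries a non-elementary convex cocompact hyperbolic metric. We study hyperbolic metrics on $M$ with convex boundary disjoint from the convex core, assuming no regularity of the boundary. We prove that their dual metrics are exactly the locally CAT(1) metrics on $\pt M$ whose closed geodesics contractible in $M$ are longer than $2\pi$, and that the dual metric determines the hyperbolic metric up to isotopy. This was known for polyhedral boundaries (Prosanov) and for smooth strictly convex ones (Schlenker). We obtain the same result for all convex bodies in $\H^3$.
\end{abstract}

\section{Introduction}

\subsection{Metric geometry of convex bodies}

The classical realization and rigidity theorems for convex surfaces come in three versions: polyhedral, smooth and general. In the general version Alexandrov~\cite{Ale} described the path metrics on the boundaries of all convex bodies, and Pogorelov~\cite{Pog} proved that such a metric determines the body. General rigidity is the hardest of these results, because uniqueness does not pass to limits.

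A convex body in $\H^3$ carries a second metric. Its supporting planes form a space-like convex surface in the de Sitter space $\dS^3$, and the path metric of this surface is called the \emph{dual metric}. For a smooth strictly convex body it is the third fundamental form. For a polyhedron it is a spherical cone-metric that records the dihedral angles. Rivin--Hodgson~\cite{RH} proved realization and rigidity for the dual metrics of polyhedra, and Schlenker~\cite{Sch96} did so for smooth bodies. We prove the general version.

\begin{dfn}
A \emph{locally CAT(1) metric} on a closed surface is a length metric on each component that induces the given topology and is CAT(1) near every point. A \emph{closed geodesic} is a locally isometric map from a circle.
\end{dfn}

\begin{thm}\label{ball}
A metric on the 2-sphere is the dual metric of a compact convex set in $\H^3$ with non-empty interior if and only if it is locally CAT(1) and all its closed geodesics are longer than $2\pi$. The convex set is unique up to isometry.
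\end{thm}

\subsection{Hyperbolic 3-manifolds with convex boundary}

Let $M$ be a compact connected oriented 3-manifold with non-empty boundary $S$. Following~\cite{Pro}, we call $M$ \emph{admissible} if its interior $N$ carries a convex cocompact hyperbolic metric and $M$ is neither a ball nor a solid torus. All components of $S$ then have genus at least two.

\begin{dfn}
A hyperbolic metric on $M$ is \emph{convex} if it is locally isometric to convex subsets of $\H^3$. It is \emph{detached} if, in addition, $S$ is disjoint from the convex core. It is \emph{regular} if $S$ is smooth with positive definite shape operator.
\end{dfn}

Regular metrics are detached. Detachment is the natural hypothesis for the dual problem, since the dual metric degenerates when $S$ meets the convex core; see~\cite[Section 1.2]{Pro}.

\begin{dfn}
A metric on $S$ is \emph{large for $M$} if every closed geodesic that is contractible in $M$ is longer than $2\pi$.
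\end{dfn}

Two cases of the dual problem have been settled for admissible $M$.

\begin{thm}[Schlenker~\cite{Sch06}]\label{sch}
The dual metrics of regular metrics on $M$ are exactly the smooth metrics on $S$ that have curvature $<1$ and are large for $M$. Each comes from a single regular metric up to isotopy.
\end{thm}

\begin{thm}[Prosanov~\cite{Pro}]\label{pro}
A spherical cone-metric on $S$ that has cone-angles $>2\pi$ and is large for $M$ is the dual metric of a detached metric with polyhedral boundary. The latter is unique up to isotopy among such metrics.
\end{thm}

The introduction of~\cite{Pro} asks for a common generalization of the smooth and polyhedral settings. Our main result provides it.

\begin{thm}\label{mt}
Let $M$ be admissible. A metric on $\pt M$ is the dual metric of a detached convex hyperbolic metric on $M$ if and only if it is locally CAT(1) and large for $M$. The hyperbolic metric is unique up to isotopy.
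\end{thm}

The correspondence is a homeomorphism; see Theorem~\ref{mtr}. The uniqueness is new even for the metrics of Theorems~\ref{sch} and~\ref{pro}, as the competitor may now have any convex boundary. Combining the three theorems, we get a regularity statement.

\begin{crl}
If the dual metric of a detached convex metric is a spherical cone-metric, then the boundary is polyhedral. If it is smooth of curvature $<1$, then the boundary is smooth and strictly convex.
\end{crl}

Let us compare Theorem~\ref{mt} with other results on non-smooth boundaries. Fillastre--Slutskiy~\cite{FS} and Labeni~\cite{Lab} realized metrics with curvature bounded above on convex surfaces in flat and anti-de Sitter spacetimes, without uniqueness. For the induced metric, Slutskiy~\cite{Slu} proved general realization in quasi-Fuchsian manifolds, and Prosanov~\cite{Pro2} proved general rigidity in Fuchsian ones. Dular--Schlenker showed that a convex core is determined by its bending lamination (outside the Fuchsian case)~\cite{DS1}, and very recently that it is determined by its induced metric~\cite{DS2}. We do not treat boundaries that meet the convex core, so our theorem does not contain~\cite{DS1}. We also leave out the solid torus.

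We deduce Theorem~\ref{mt} from Theorem~\ref{sch} by approximation. The main point is an estimate, proved in Section~\ref{irsec}, for the speed of a family of regular metrics whose dual metrics vary conformally. Its constants do not depend on the principal curvatures of the boundary. In view of the Schl\"afli formula, it expresses a semi-concavity of the volume. Section~\ref{psec} establishes properness under uniform convergence of dual metrics. In Section~\ref{fsec} we join smooth approximations of a dual metric by conformal paths that are short in a Sobolev norm, and integrate the estimate along them.

The plan of integrating a uniform second-variation inequality along short paths is that of Dular--Schlenker~\cite{DS2}. They carry it out for induced metrics of constant curvature, which form a finite-dimensional family. Our Lemma~\ref{bochner} is a counterpart of their integration by parts for the third fundamental form and for arbitrary conformal variations. It belongs to the Calabi--Weil Bochner technique, in the form with boundary terms used by Hodgson--Kerckhoff~\cite{HK}. The description of singular metrics by conformal factors goes back to Reshetnyak~\cite{Res}.

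\section{Preliminaries}

Until Section~\ref{ballsec} the manifold $M$ is admissible. The letters $c$ and $C$ denote positive constants that may change from line to line. Constructions on $S$ are made componentwise.

\subsection{The duality}

We regard $\H^3=\{\la x,x\ra=-1,\ x_0>0\}$ and $\dS^3=\{\la n,n\ra=1\}$ as quadrics in the Minkowski space $\R^{3,1}$. A point $n\in\dS^3$ defines the half-space $\{\la\cdot,n\ra\le0\}$ of $\H^3$. For $p$ in this half-space, $-\la p,n\ra$ is the hyperbolic sine of the distance from $p$ to its boundary plane.

Let $Q\subset\H^3$ be closed and convex. We call $(x,n)$ a \emph{contact pair} if $Q$ lies in the half-space of $n$, $x\in Q$ and $\la x,n\ra=0$. The points $n$ of contact pairs form the \emph{dual surface} of $Q$. The map $(x,n)\mapsto x\cosh1+n\sinh1$ identifies the set of contact pairs with the $C^1$ surface at distance one from $Q$.

Suppose that $o=(1,0,0,0)\in Q$. Write $n=(\sinh r,\theta\cosh r)$ with $\theta$ in the unit 2-sphere. The de Sitter metric becomes
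\begin{equation}\label{graph}
-dr^2+\cosh^2r\,d\theta^2 .
\end{equation}
The dual surface lies in the graph of the function $r(\theta)\ge0$ for which $\tanh r$ is the Euclidean support function of $Q$ in the Klein ball. This support function is 1-Lipschitz, and the graph is taken over the set where it is less than one.

For a smooth strictly convex boundary let $B$ be the shape operator, $H=\tr B$, and let $\II$ and $\III$ be the second and third fundamental forms. We use the area form $dA$ and the forms
$$\mu=H\,dA,\qquad dA^*=\det B\,dA.$$
The dual surface has metric $\III$, area form $dA^*$, unit normal $x$ and shape operator $B^{-1}$. Hence its unit speed geodesics satisfy
\begin{equation}\label{ode}
n''+n=ax,\qquad a\ge0 .
\end{equation}

\subsection{The space of convex metrics}\label{space}

We refer to~\cite[Section 2.3]{Pro} for the following facts. The space $\mc{CH}(N)$ of isotopy classes of convex cocompact metrics is a smooth manifold, locally parametrized by holonomy. By the Ahlfors--Bers Theorem, the conformal structure at infinity identifies it with the Teichm\"uller space of $S$. An isotopy class of convex metrics on $M$ amounts to a point $s\in\mc{CH}(N)$ and a compact set $K\subset N(s)$ whose preimage $\tilde K\subset\H^3$ is convex with non-empty interior. The set $\tilde K$ contains the convex hull $\conv\Lambda$ of the limit set, which covers the convex core.

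Let $\mc K$ be the set of detached pairs $(s,K)$. We usually omit $s$. Near a given $s$, the Ehresmann--Thurston Theorem~\cite[Theorem 1.7.1]{CEG} represents the points of $\mc{CH}(N)$ by a smooth family of hyperbolic metrics $\bar g_s$ on an arbitrarily large compact domain $\mc W\subset N$. We topologize $\mc K$ by convergence of $s$ and Hausdorff convergence of $K$ in $\mc W$.

The squared distance to a convex set is strongly convex on compact subsets of the complement. Smoothing it~\cite{GW} and taking sublevel sets shows that regular elements are dense in $\mc K$. In the same way, every $K\in\mc K$ contains a regular set $M'$ in its interior. For nearby $s$ the set $M'$ is still convex, so it contains the convex core. It also lies in the interior of all convex sets close to $K$. By the Blaschke Selection Theorem, the metrizable space $\mc K$ is locally compact.

On a small compact neighborhood in $\mc K$ we use the distance
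\begin{equation}\label{dist}
|s-s'|+\sup_{\|F\|_{C^1(\mc W)}\le1}\Big|\int_KF\,d\vol_s-\int_{K'}F\,d\vol_{s'}\Big|,
\end{equation}
with $|s-s'|$ taken in a chart. It is continuous and separates points, so it induces the topology.

\begin{lm}\label{planes}
Locally uniformly in $K\in\mc K$, all contact pairs $(x,n)$ of $\tilde K$ and all $p\in\conv\Lambda$ satisfy
$$c\cosh\dist(x,p)\le-\la p,n\ra\le\cosh\dist(x,p).$$
\end{lm}

\begin{proof}
The upper bound is clear. By detachment, $-\la\cdot,n\ra\ge c$ on $\conv\Lambda$. Choose $q\in\conv\Lambda$ at bounded distance from $x$. Represent a point of $\Lambda$ by a null vector $\xi$ with $\la q,\xi\ra=-1$. The ray $e^{-t}q+\xi\sinh t$ lies in $\conv\Lambda$, so $c\le Ce^{-t}-\la\xi,n\ra\sinh t$. Fixing a large $t$, we get $-\la\xi,n\ra\ge-c\la\xi,q\ra$ with a new $c$. This inequality is linear in $\xi$, so it holds with $p$ in place of $\xi$.
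\end{proof}

\subsection{Dual metrics}\label{dualsec}

Let $K\in\mc K$. A plane that misses the interior of $\tilde K$ cannot be asymptotic to a ray of $\conv\Lambda$. So the dual surface of $\tilde K$ is the whole graph described after~\eqref{graph}. It is convex, and its supporting planes at $n$ are the planes $x^\perp$ for contact pairs $(x,n)$. By Lemma~\ref{planes}, $x$ stays bounded when $n$ does. Hence these planes are locally uniformly space-like.

The group $\pi_1(M)$ acts cocompactly on the dual surface. It acts freely and properly discontinuously on a neighborhood of it~\cite[Section 2.5]{Pro}. The quotient is a closed Lipschitz surface $\Sigma^*(K)$ in a de Sitter manifold. The \emph{dual metric} $d(K)$ is the infimum of de Sitter lengths of Lipschitz curves in $\Sigma^*(K)$. Let $\hat\Sigma(K)\cong S$ be the surface at distance one from $K$. The projection $\hat\Sigma(K)\to\Sigma^*(K)$ has compact convex fibers, so it is a homotopy equivalence. This identifies $\Sigma^*(K)$ with $S$ up to isotopy.

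Fix a smooth future unit vector field $Z^*$ near $\Sigma^*(K)$. By the Ehresmann--Thurston Theorem, a neighborhood of $\Sigma^*(K)$ carries a smooth family of de Sitter metrics with the holonomies of the $\bar g_s$. Limits of contact pairs are contact pairs. Thus for $K'$ near $K$ the surfaces $\Sigma^*(K')$ lie in this neighborhood, are uniformly space-like, and are uniformly Lipschitz graphs over the local orbit space of $Z^*$. We identify this smooth surface with $S$. Each $\Sigma^*(K')$ then has a metric tensor, defined almost everywhere on $S$ and uniformly comparable to a fixed smooth one.

Statements similar to the next one appear in~\cite{FS,Lab} for other spacetimes.

\begin{lm}\label{cont}
If $K_i\to K$ in $\mc K$, then the metric tensors converge almost everywhere and $d(K_i)\to d(K)$ uniformly.
\end{lm}

\begin{proof}
Let $n_i(t)$ be uniformly Lipschitz curves on the dual surfaces of $\tilde K_i$ that converge uniformly to $n(t)$. Choose measurable $x_i(t)$ forming contact pairs with $n_i(t)$. They are uniformly bounded. The function $\la n_i(\cdot),x_i(t)\ra$ is maximal at $t$, so $\la n_i',x_i\ra=0$ almost everywhere. For the same reason $n'(t)$ is orthogonal to every contact point of $n(t)$. Hence $\la n',x_i\ra\to0$ almost everywhere.

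Suppose first that all the curves lie over one curve in $S$. Then $n_i'-n'$ is a multiple of $Z^*$ up to $o(1)$. Pairing with $x_i$ shows that $n_i'\to n'$ almost everywhere. This gives the convergence of tensors and the inequality $\limsup d(K_i)\le d(K)$.

In general, put $T=n'/|n'|$, with $T=0$ where $n'=0$. The Cauchy--Schwarz Inequality in the Euclidean space $x_i^\perp$ gives
$$\la n_i',T\ra\le|n_i'|\sqrt{1+\la T,x_i\ra^2}.$$
We integrate and use that $n_i'\to n'$ weakly. It follows that the length of $n$ is at most the lower limit of the lengths of $n_i$. Applying this to almost shortest curves gives $d(K)\le\liminf d(K_i)$. The distances are uniformly Lipschitz, so they converge uniformly.
\end{proof}

Let $D$ be a component of $\pt\tilde M$. We lift metrics on $S$ to length metrics on $D$. Uniform convergence on $S$ implies locally uniform convergence on $D$. A metric is large for $M$ exactly when no such $D$ has a closed geodesic of length $\le2\pi$. We will use the following criterion~\cite[Proposition II.4.16]{BH}. For $k>0$, a cocompact proper length space that is locally CAT($k$) is CAT($k$) if and only if it contains no isometrically embedded circle shorter than $2\pi/\sqrt k$.

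\begin{lm}\label{nec}
For every $K\in\mc K$ the metric $d(K)$ is locally CAT(1) and large for $M$.
\end{lm}

\begin{proof}
Take regular $K_i\to K$. By Theorem~\ref{sch} and the criterion above, $(D,d(K_i))$ is CAT(1). So the limit $(D,d(K))$ is CAT(1) too. It remains to exclude a closed geodesic $n:\R/2\pi\mathbb Z\to D\subset\dS^3$ of length $2\pi$.

By uniqueness of short geodesics, short arcs of $n$ are limits of geodesics for $K_i$. In~\eqref{ode} the vectors $n_i'$ and $x_i$ are bounded, and hence so are the integrals of $a_i$. In the limit we get
$$n''+n=m,\qquad m=x(t)\,d\lambda(t),\qquad\la n,m\ra=0,$$
where $\lambda$ is a finite non-negative measure and $x(t)\in\H^3$.

Let $G$ be the $2\pi$-periodic function equal to $(\pi-t)\sin t$ on $[0,2\pi]$. Then $G''+G=2\pi\delta_0-2\cos$, so $G*m=2\pi n-2\cos*\,n$. The measure $m=n''+n$ annihilates $\cos$ and $\sin$. Pairing with $m$, we obtain
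$$\iint G(t-t')\,\la x(t),x(t')\ra\,d\lambda(t)\,d\lambda(t')=0 .$$
Here $\la x(t),x(t')\ra\le-1$, while $G$ is non-negative and vanishes only at multiples of $\pi$. So $\lambda$ is supported in two antipodal points, say $0$ and $\pi$. Then $n''+n=0$ on $(0,\pi)$, whence $n(\pi)=-n(0)$. Thus $\tilde K$ lies in a plane, which is impossible.
\end{proof}

Let $\mc D$ be the set of isotopy classes of locally CAT(1) metrics on $S$ that are large for $M$. The distance between two classes of metrics is the infimum of uniform distances between representatives. If it vanishes, the Arzel\`a--Ascoli Theorem gives an isometry homotopic, hence isotopic, to the identity. By Lemmas~\ref{cont} and~\ref{nec}, $K\mapsto d(K)$ is a continuous map $\mc K\to\mc D$. Theorem~\ref{mt} is contained in the following statement.

\begin{thm}\label{mtr}
The map $\mc K\to\mc D$ is a homeomorphism.
\end{thm}

\subsection{Conformal factors}

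Put $\kappa=-1$. We represent the points of the Teichm\"uller space by a smooth family of metrics $\sigma$ of curvature $\kappa$. A smooth metric $e^{2f}\sigma$ has curvature $<1$ if and only if
\begin{equation}\label{curv}
\Delta_\sigma f+e^{2f}-\kappa>0 .
\end{equation}
We write $\|f\|$ for the norm in $W^{1,4/3}(S)$. Recall that $W^{1,4/3}\subset L^4$.

\begin{lm}\label{conf}
To every $K\in\mc K$ one can assign a pair $(\sigma,f)$, depending only on $d(K)\in\mc D$, with the following property. If regular $K_i$ converge to $K$, then their dual metrics are isotopic to $e^{2f_i}\sigma_i$, where $\sigma_i\to\sigma$, $f_i\le C$ and $\|f_i-f\|\to0$.
\end{lm}

\begin{proof}
We use standard facts on quasiconformal maps~\cite{AIM}. Let $h$ be the metric tensor of $\Sigma^*(K)$. The Measurable Riemann Mapping Theorem gives a metric $\sigma$ and a quasiconformal map $w:(S,h)\to(S,\sigma)$ that is isotopic to the identity and conformal almost everywhere. Define $f$ by $w_*dA_h=e^{2f}dA_\sigma$.

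At almost every point $z$ the dual surface has only one supporting plane, and the supporting planes at nearby points are close to it. There $d(K)(y,y')$ is asymptotic to the $h_z$-norm of $y-y'$ as $y,y'\to z$. An isometry between two dual metrics is bi-Lipschitz, so it preserves the tensors almost everywhere. Thus $(\sigma,f)$ depends only on the class of $d(K)$.

By Lemma~\ref{cont}, the uniformizing maps $w_i$ for $K_i$ are uniformly quasiconformal, and their Beltrami coefficients converge almost everywhere. Hence $\sigma_i\to\sigma$ and $w_i\to w$ uniformly, so $e^{2f_i}\to e^{2f}$ weakly. By Bojarski's theorem on the Jacobians of quasiconformal maps, the functions $e^{2f_i}$ are bounded in $L^p$ for some $p>1$.

By~\eqref{curv}, the negative part of $\Delta_{\sigma_i}f_i$ is bounded in $L^p$. The integral of $\Delta_{\sigma_i}f_i$ is zero, so the whole Laplacian is bounded in $L^1$. The Green representation shows that $f_i$ minus its mean is bounded from above and precompact in $W^{1,4/3}$. The means are bounded because the areas converge to a positive limit. The weak convergence of $e^{2f_i}$ identifies every limit point of $f_i$ with $f$.
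\end{proof}

\section{Uniform infinitesimal rigidity}\label{irsec}

For a smooth family of regular sets $K_t$ we denote by $|\dot K|$ its speed with respect to~\eqref{dist}. When the boundaries are smoothly parametrized by $S$, we regard $\III$, $\mu$ and $dA^*$ as objects on $S$ that depend on $t$. A dot denotes the derivative in $t$. This section is devoted to the following estimate.

\begin{lm}\label{est}
Every point of $\mc K$ has a neighborhood $\mc U$ and constants $c,C$ such that every smooth family of regular $K_t\in\mc U$ with $\dot\III=2\varphi\,\III$ satisfies
$$c\,|\dot K|^2\le-\int_S\varphi\,\dot\mu+C\int_S\varphi^2(\mu+dA^*).$$
\end{lm}

We begin with an inequality that involves no unknown constants. Below $n$ is the outward normal and $J=n\times{}$ is the rotation of $TS$ by $\pi/2$. Operators on $S$ refer to the induced metric unless stated otherwise.

\begin{lm}\label{bochner}
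Let $g_t$ be a smooth family of regular metrics on $M$ with $\dot\III=2\varphi\,\III$ at $t=0$. Let $\chi$ solve $\Delta\chi-2\chi=\varphi H$ on $S$. There is a smooth vector field $u$ on $M$, equal on $S$ to $U+\chi n$ with $U$ tangent, such that $\alpha=\frac12(\dot g+\mc L_ug)$ satisfies
\begin{equation}\label{main}
\int_M|\alpha|^2+\int_S\big(H\chi^2+\II(J\nabla\chi,J\nabla\chi)+\II(U,U)\big)dA\le\int_S\big(\varphi^2\mu-\varphi\dot\mu-4\chi\varphi\,dA^*\big).
\end{equation}
\end{lm}

\begin{proof}
Let $e$ be the identity of $TM$, viewed as a $TM$-valued 1-form. For such forms put
$$(\alpha\times e)(X,Y)=\alpha X\times Y-\alpha Y\times X,\qquad\la\alpha\wedge\beta\ra(X,Y)=\la\alpha X,\beta Y\ra-\la\alpha Y,\beta X\ra.$$
Define the vector field $\sk\alpha$ by $\la\alpha\wedge e\ra=\iota_{\sk\alpha}\vol$. It vanishes exactly when $\alpha$ is symmetric. Call a pair $(\alpha,\beta)$ \emph{closed} if
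\begin{equation}\label{closed}
d^\nabla\alpha=-\beta\times e,\qquad d^\nabla\beta=\alpha\times e .
\end{equation}
For a closed pair the Leibniz rule gives
\begin{equation}\label{leib}
\begin{gathered}
\dv\sk\alpha=-2\tr\beta,\qquad\dv\sk\beta=2\tr\alpha,\\
d\la\alpha\wedge\beta\ra=\big(\tr(\alpha^2)-(\tr\alpha)^2+\tr(\beta^2)-(\tr\beta)^2\big)\vol .
\end{gathered}
\end{equation}

\emph{Step 1: the deformation.} Choose bundle isometries $e_t:(TM,g_t)\to(TM,g_0)$ with $e_0=e$ that send the outward normal to $n$. They carry the Levi-Civita connections to metric connections $\nabla^t=\nabla+t\beta_0\times{}+O(t^2)$. Put $\alpha_0=\dot e$. Its symmetric part is $\dot g/2$. We have $d^{\nabla^t}e_t=0$, and the curvature of $\nabla^t$ is $R^t(X,Y)=(e_tX\times e_tY)\times{}$. Differentiating these equations shows that $(\alpha_0,\beta_0)$ is closed.

On $TS$ we have $\III_t=\la\nabla^tn,\nabla^tn\ra$. So the derivative of $\nabla^tn$ equals $\varphi B$ plus a multiple of $JB$. We remove the latter by composing $e_t$ with rotations that fix $n$ along $S$. Then on $TS$ the form $\alpha_0$ takes tangent values, and
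$$\beta_0=\varphi JB+\tau n$$
for a 1-form $\tau$ on $S$. The normal component of the second equation in~\eqref{closed} gives
\begin{equation}\label{tau}
d\tau=\tr(\alpha_0|_{TS})\,dA+\la B\wedge\varphi JB\ra=\tr(\alpha_0|_{TS})\,dA-2\varphi\,dA^* .
\end{equation}
Differentiating $\mu_t=\la J\nabla^tn\wedge e_t\ra$, we get $\dot\mu=\varphi\mu+\la JB\wedge\alpha_0\ra$. Hence on $S$
\begin{equation}\label{t0}
\la\alpha_0\wedge\beta_0\ra=\varphi^2\mu-\varphi\dot\mu .
\end{equation}

\emph{Step 2: the gauge.} Any vector fields $u,v$ define a closed pair
$$\alpha'X=\nabla_Xu+X\times v,\qquad\beta'X=\nabla_Xv-X\times u .$$
Put $\alpha=\alpha_0+\alpha'$ and $\beta=\beta_0+\beta'$. Then
$$\sk\alpha=\sk\alpha_0+\curl u-2v,\qquad\sk\beta=\sk\beta_0+\curl v+2u .$$
Let $W=-J\nabla\chi$ and $E=2\sk\alpha_0-\curl\sk\beta_0$. We choose $v$ so that
$$\curl\curl v+4v=E,\qquad v^\top=W\ \text{ on }S.$$
To find it, solve $(\curl\curl-\nabla\dv+4)v=E-\frac14\nabla\dv E$ with $v^\top=W$ and $\dv v=\frac14\dv E$ on $S$. These are the relative boundary conditions for the Hodge Laplacian, so there is a unique smooth solution~\cite{Schw}. The function $\dv v-\frac14\dv E$ vanishes on $S$ and is annihilated by $4-\Delta$. It is therefore zero, and $v$ is as required.

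Set $u=-\frac12(\sk\beta_0+\curl v)$. Then $\sk\alpha=\sk\beta=0$, and in particular $\alpha=\frac12(\dot g+\mc L_ug)$. On $S$ we have
$$0=\la\sk\beta,n\ra=\varphi H-\Delta\chi+2\la u,n\ra,$$
so $\la u,n\ra=\chi$. By~\eqref{leib}, the symmetric forms $\alpha$ and $\beta$ are traceless, and
\begin{equation}\label{stokes}
\int_M(|\alpha|^2+|\beta|^2)=\int_S\la\alpha\wedge\beta\ra .
\end{equation}

\emph{Step 3: the boundary terms.} For any closed pair $(\alpha_1,\beta_1)$, integration by parts on $S$ gives
\begin{equation}\label{pair}
\int_S\la\alpha'\wedge\beta_1\ra=\int_S\la\alpha_1\wedge\beta'\ra=-\int_S\big(\la u,\alpha_1\times e\ra+\la v,\beta_1\times e\ra\big).
\end{equation}
To evaluate this, note that if a form restricts on $TS$ to $T+\la P,\cdot\ra n$ with $T$ and $P$ tangent, then its product with $e$ restricts to $((\tr T)n-P)\,dA$. For the pair $(\alpha_0,\beta_0)$ we use~\eqref{tau} and get
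\begin{equation}\label{t1}
\int_S\la\alpha'\wedge\beta_0\ra=\int_S\la\alpha_0\wedge\beta'\ra=-\int_S\big(\chi\tr(\alpha_0|_{TS})\,dA+d\chi\wedge\tau\big)=-2\int_S\chi\varphi\,dA^* .
\end{equation}
Write $v=W+wn$ on $S$. Then on $TS$
\begin{align*}
\alpha'&=\nabla U+\chi B-wJ+\la\nabla\chi-BU-JW,\cdot\ra n,\\
\beta'&=\nabla W+wB+\chi J+\la\nabla w-BW+JU,\cdot\ra n .
\end{align*}
Formula~\eqref{pair} for the pair $(\alpha',\beta')$ yields
\begin{equation}\label{t2}
\begin{split}
\int_S\la\alpha'\wedge\beta'\ra={}&-\int_S\big(H\chi^2+Hw^2+\II(U,U)+\II(W,W)\big)dA\\
&+2\int_S\big(\la U,\nabla\chi-JW\ra+\la W,\nabla w\ra\big)dA .
\end{split}
\end{equation}
The last integral vanishes because $JW=\nabla\chi$ and $\dv W=0$. We substitute~\eqref{t0},~\eqref{t1} and~\eqref{t2} into~\eqref{stokes} and discard the terms $|\beta|^2$ and $Hw^2$.
\end{proof}

\begin{lm}\label{trace}
For all regular sets in a neighborhood of a point of $\mc K$ and all smooth functions $\chi,\psi$ on $S$ we have
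\begin{align}
\int_S\chi^2dA^*&\le C\int_S\big(H\chi^2+\II(J\nabla\chi,J\nabla\chi)\big)dA,\label{tr1}\\
\int_S|\psi|\,\mu&\le C\int_S\big(|\psi|+|d\psi|_{\III}\big)dA^*.\label{tr2}
\end{align}
\end{lm}

\begin{proof}
Near a boundary point of a convex set, the direction away from a fixed interior point makes a uniformly acute angle with all outward normals. A partition of unity gives a smooth field $Z$ on $\mc W$ with $\la Z,n\ra\ge1$ for all sets of the neighborhood. The operator $P=H-B$ is positive, is divergence-free by the Codazzi equation, and satisfies $\la PX,X\ra=\II(JX,JX)$. Hence
$$\dv(PZ^\top)=\tr\big(P(\nabla Z)^\top\big)-2\la Z,n\ra\det B\le CH-2\det B .$$
We multiply by $\chi^2$ and integrate. Since $2|\chi\la PZ^\top,\nabla\chi\ra|\le CH\chi^2+\la P\nabla\chi,\nabla\chi\ra$, we get~\eqref{tr1}.

Along the dual surface write $Z^*=T+\lambda x$ with $T$ tangent and $\lambda\ge1$. The tangential trace of $\nabla Z^*$ is $\dv_{\III}T+\lambda\tr B^{-1}$. This trace and $T$ are bounded, since the surfaces are uniformly space-like. We multiply by $|\psi|$, integrate, and use $\tr B^{-1}dA^*=\mu$. This gives~\eqref{tr2}.
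\end{proof}

\begin{proof}[Proof of Lemma~\ref{est}]
Extend the parametrizations of the boundaries to diffeomorphisms $j_t:M\to K_t$ and apply Lemma~\ref{bochner} to $j_t^*\bar g_{s(t)}$. By~\eqref{tr1} and the Cauchy--Schwarz Inequality, we can absorb the term with $\chi\varphi$ in~\eqref{main}. Thus
\begin{equation}\label{alpha}
\int_{K_t}|\alpha|^2\le-\int_S\varphi\dot\mu+C\int_S\varphi^2(\mu+dA^*).
\end{equation}
Put $Y=\pt_tj_t+u$. On $K_t$ we have
\begin{equation}\label{Y}
2\alpha=\dot s\cdot\pt_s\bar g_s+\mc L_Y\bar g_s,
\end{equation}
and the normal velocity of $\pt K_t$ is $\la Y,n\ra-\chi$.

Take the fixed domain $M'\subset K_t$ from Section~\ref{space}. The right side of~\eqref{Y} is a linear map of $(\dot s,Y)$, with $Y\in W^{1,2}(M')$, into $L^2(M')$. By Korn's Inequality it has closed range. It is injective: if the value is zero, then the holonomy is stationary up to conjugation, so $\dot s=0$, and $Y$ is a Killing field of a non-elementary manifold, so $Y=0$. Hence this map is bounded from below, uniformly for nearby $s$:
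$$|\dot s|+\|Y\|_{L^2(M')}\le C\|\alpha\|_{L^2(K_t)} .$$

We extend the bound on $Y$ to $K_t$ by convexity. Fix a ball $\mc B$ in the preimage of $M'$ in $\H^3$. Let $x$ lie in a bounded fundamental domain in $\tilde K_t$. Along a geodesic $\gamma$ the derivative of $\la Y,\gamma'\ra$ is $\frac12\mc L_Y\bar g_s(\gamma',\gamma')$. The segments from $x$ to $\mc B$ lie in $\tilde K_t$, and their directions fill a cone of aperture bounded from below. Averaging over them gives
$$|Y(x)|\le C\int_{\mc B}|Y|+C\int|\mc L_Y\bar g_s|(z)\,\dist(x,z)^{-2}\,d\vol(z),$$
where the last integral is over a bounded part of $\tilde K_t$. Integrating in $x$, we obtain $\|Y\|_{L^1(K_t)}\le C\|\alpha\|_{L^2(K_t)}$. By~\eqref{Y}, the same bound holds for $\dv Y$.

The operator $(2-\Delta)^{-1}$ preserves positivity, so $2\int|\chi|\,dA\le\int|\varphi|\,\mu$. For $\|F\|_{C^1}\le1$ we have
$$\frac d{dt}\int_{K_t}F\,d\vol_s=\int_{K_t}\dv(FY)\,d\vol_s-\int_SF\chi\,dA+O(|\dot s|).$$
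Therefore $|\dot K|\le C\|\alpha\|_{L^2(K_t)}+C\int|\varphi|\,\mu$. The total mass of $\mu$ is bounded by~\eqref{tr2}, so $(\int|\varphi|\,\mu)^2\le C\int\varphi^2\mu$. Now~\eqref{alpha} completes the proof.
\end{proof}

To integrate Lemma~\ref{est} we need the solutions in Theorem~\ref{sch} to depend smoothly on parameters.

\begin{lm}\label{smooth}
Let $h_t$ be a smooth finite-dimensional family of Riemannian metrics on $S$, where $h_0$ is the third fundamental form of a regular set $K_0$. For small $t$ there is a smooth family of regular sets $K_t$ with smoothly parametrized boundaries and $\III_t=h_t$.
\end{lm}

\begin{proof}
Equivariant strictly convex immersions into $\H^3$ with third fundamental form $h_t$ correspond to positive $h_t$-self-adjoint operators $A=B^{-1}$ that satisfy the Gauss--Codazzi equations
\begin{equation}\label{gc}
\det A=1-\mathrm{curv}(h_t),\qquad d^{\nabla^{h_t}}A=0 .
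\end{equation}
The variations of $A$ preserving the first equation are the real parts of smooth quadratic differentials for the conformal structure of $\II$. On them the second equation is $\bar\pt$ plus a term of order zero. In genus $k\ge2$ the bundle has degree $4k-4>2k-2$, so this operator is surjective with kernel of dimension $6k-6$~\cite[Theorem C.1.10]{MS}. We apply the Implicit Function Theorem in H\"older spaces and elliptic regularity. The solutions $A$ near the initial one form a manifold of dimension $\dim\mc{CH}(N)$ that depends smoothly on $t$.

The holonomy of each boundary component is non-elementary. Near it the space of conjugacy classes of representations is a manifold of dimension $12k-12$. We require that the holonomies of $A$ equal the restrictions of the holonomy of $s\in\mc{CH}(N)$. This system has as many equations as unknowns $(A,s)$.

An element $(\dot A,\dot s)$ of the kernel of its linearization is tangent to a family of regular metrics with $\dot\III=0$. Lemma~\ref{bochner} with $\varphi=0$ gives $\alpha=0$ and $u|_S=0$. So the holonomy and the induced metric are stationary, that is, $\dot s=0$ and $\dot A=0$. The Implicit Function Theorem provides a smooth solution $(A_t,s_t)$. The resulting surfaces in $N(s_t)$ are close to $\pt K_0$, so they bound regular sets.
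\end{proof}

\section{Properness}\label{psec}

In this section we prove the following compactness statement.

\begin{lm}\label{proper}
Let $K_i\in\mc K$ be regular, and let their dual metrics $d_i$ converge to $d\in\mc D$. Then a subsequence of $K_i$ converges in $\mc K$.
\end{lm}

As in~\cite{RH,Sch96,Pro}, a degeneration will produce a closed geodesic of length $2\pi$. Since $d$ has no regularity, we detect it with the help of equidistant surfaces.

\begin{proof}
Choose representatives so that $d_i\to d$ uniformly. There is $\delta>0$ such that, for large $i$, every loop that is not contractible in $S$ has $d_i$-length at least $\delta$. Let $\hat\Sigma_i=\hat\Sigma(K_i)$. Its metric $\hat h_i$ is obtained from the induced metric of $\pt K_i$ by applying $\cosh1+B\sinh1$. So $\hat h_i\ge\III_i$, and the principal curvatures of $\hat\Sigma_i$ lie between $\tanh1$ and $\coth1$.

\emph{Step 1: the measures $dA$ and $dA^*$ have bounded mass.} Fix a fine triangulation of $S$ and replace its edges by shortest $d_i$-geodesics. The covers $(D,d_i)$ are CAT(1). By Reshetnyak's Majorization Theorem~\cite{Res68}, each resulting triangle bounds a Lipschitz disk of small diameter and of area at most $2\pi$. These disks define a map $S\to S$ that is close to the identity, hence surjective. This bounds $\int dA^*$. By the Gauss equation and the Gauss--Bonnet Theorem, $\int dA-\int dA^*$ depends only on $S$.

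\emph{Step 2: the components of $\hat\Sigma_i$ have bounded diameter.} Suppose not. By Step 1 there are balls in $\hat\Sigma_i$, with centers $y_i$ and radii tending to infinity, on which the mass of $dA+dA^*$ tends to zero. Lift $y_i$ to $D$. The preimages of a point are $\delta$-separated, and $\hat h_i$ has curvature at least $-1$. So the covering has bounded multiplicity on balls of any fixed radius $R$. Hence the mass of the $R$-ball about $y_i$ in $D$ also tends to zero.

Normalize so that the point of $\tilde K_i$ closest to $y_i$ is $o$. A subsequence of $\tilde K_i$ converges to a closed convex set $Q\ni o$, and the surfaces at distance one converge locally in $C^1$. The measures $dA$ and $dA^*$ are coefficients of the local Steiner formula, so they are defined for all convex sets and are weakly continuous; see~\cite{Koh}. Thus both vanish on a component of the surface at distance one from $Q$. The vanishing of $dA$ forces $\dim Q\le1$. An endpoint of $Q$ would contribute at least $2\pi$ to $dA^*$. So $Q$ is a complete geodesic.

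By convexity, the closures of $\tilde K_i$ in the Klein ball converge to a diameter. Let $\theta$ run over the great circle orthogonal to it. In the notation of~\eqref{graph}, $r_i(\theta)\to0$ uniformly. We obtain loops $c_i(\theta)$ in the dual surfaces that converge in $\R^{3,1}$ to $(0,\theta)$. If $\theta$ and $\theta'$ make an angle $\omega\le1$, then by~\eqref{graph} the distance $L$ between $c_i(\theta)$ and $c_i(\theta')$ is at most $\omega+o(1)$. Let $n:[0,L]\to\dS^3$ be the geodesic of the dual surface that joins them. By~\eqref{ode},
$$n(0)+n(L)-2\cos(L/2)\,n(L/2)=\int_0^L\sin\big(\min(t,L-t)\big)\,a(t)x(t)\,dt .$$
The right side lies in the closed future cone. The time coordinate of the left side is at most $o(1)$, because that of $n(L/2)$ is non-negative. Hence both sides tend to zero. Comparing the Minkowski norms of $n(0)+n(L)$ and $2\cos(L/2)\,n(L/2)$, we find that $L\to\omega$.

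After applying deck transformations, a subsequence of the loops $c_i$ therefore converges to a closed geodesic of length $2\pi$ in a cover $(D,d)$. This contradicts the largeness of $d$.

\emph{Step 3: the ambient manifolds converge.} By Step 2 and the lower curvature bound, the areas of $\hat h_i$ are bounded. Fix a hyperbolic metric $\sigma$ on $S$. By uniform convergence, sufficiently short $d_i$-arcs have small $\sigma$-diameter. Subdividing loops, we get $\ell_\sigma(\gamma)\le C\ell_{d_i}(\gamma)$ for the infimal lengths in all free homotopy classes $\gamma$. So the extremal lengths of simple closed curves satisfy
$$\mathrm{Ext}_{\hat h_i}(\gamma)\ge\frac{\ell_{\hat h_i}(\gamma)^2}{\mathrm{area}(\hat h_i)}\ge c\,\ell_\sigma(\gamma)^2\ge c\,\mathrm{Ext}_\sigma(\gamma).$$
By Kerckhoff's formula for the Teichm\"uller distance~\cite{Ker}, the conformal structures of $\hat h_i$ stay in a compact set. The normal flow from $\hat\Sigma_i$ to the boundary at infinity is uniformly quasiconformal. By the Ahlfors--Bers Theorem, a subsequence of $s_i$ converges to some $s\in\mc{CH}(N)$.

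The fundamental group of a component of $\hat\Sigma_i$ is generated by loops of bounded length, and one of them is non-trivial in $M$. The lengths of closed geodesics in $N(s_i)$ are bounded from below, so this loop is at bounded distance from a closed geodesic. Thus $K_i$ stays at bounded distance from the convex core. A subsequence converges to a compact set $K\subset N(s)$ with convex preimage.

\emph{Step 4: the limit is detached.} Otherwise some contact pair $(x,n)$ of $\tilde K$ has $x\in\conv\Lambda$. The plane of $n$ then contains a ray of $\conv\Lambda$, and all points of this ray form contact pairs with $n$. These pairs define an unbounded curve in the preimage of the compact surface $\hat\Sigma(K)$. So there are points $y,y'$ on this curve and a deck transformation $\gamma\ne1$ such that $y$ and $\gamma y'$ are at intrinsic distance less than $\delta/2$.

Approximate $y$ and $y'$ by points for $K_i$. The corresponding dual points $n_i$ and $n_i'$ both tend to $n$, so $d_i(n_i,n_i')\to0$ by~\eqref{graph}. Since $\III_i\le\hat h_i$, we also have $d_i(n_i,\gamma n_i')\le\delta/2+o(1)$. Both distances are taken in $D$. For large $i$ this contradicts the choice of $\delta$. Hence $K\in\mc K$.
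\end{proof}

\section{Final steps}\label{fsec}

\subsection{Smooth approximation}

\begin{lm}\label{approx}
Every $d\in\mc D$ is a uniform limit of smooth metrics that have curvature $<1$ and are large for $M$.
\end{lm}

\begin{proof}
By~\cite[Theorem 1.4]{CHRT}, a locally CAT(1) metric on a surface is a uniform limit of smooth Riemannian metrics $d_i$ of curvature $\le1$. After a slight rescaling their curvatures are at most $k_i$, where $k_i<1$ and $k_i\to1$. Suppose that infinitely many $d_i$ are not large for $M$. Then a cover $(D,d_i)$ is not CAT($k_i$), so it contains an isometrically embedded circle shorter than $2\pi/\sqrt{k_i}$. If the lengths do not tend to zero, translates of these circles subconverge to a closed geodesic of length $\le2\pi$ in $(D,d)$. This is impossible. So the lengths tend to zero, and the circles bound disks whose diameters tend to zero.

However, a disk of curvature $\le1$ with geodesic boundary has a point at distance at least $\pi/2$ from the boundary. Suppose that it has none. Then no minimizing normal segment reaches a focal point. Call two distinct boundary points \emph{partners} if minimizing normal segments from them end at the same point. Every boundary point has a partner, as its cut point is not focal. The normal exponential map is locally injective along minimizing segments, so the set of pairs of partners is compact. Take a shortest boundary arc whose ends are partners. Minimizing segments do not cross, so an interior point of this arc has a partner in the closed arc. This gives a shorter arc, a contradiction.
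\end{proof}

For uniqueness we need approximations and paths inside one conformal class. Condition~\eqref{curv} is not convex in $f$, and we repair this by the following correction. Let $F\ge0$ and $0<\rho\le C$ be smooth functions with $\int\rho\ge c$. Put $a=\int F/\int\rho$, and define $v=v(F,\rho)$ by $\Delta_\sigma v=F-a\rho$ and $\min v=a/2$. Then
\begin{equation}\label{corr}
v\ge0,\qquad\Delta_\sigma v+2\rho v\ge F,\qquad\sup v+\|v\|\le C\|F\|_{L^2}.
\end{equation}
The last bound follows from the $W^{2,2}$ estimate and is locally uniform in $\sigma$.

\begin{lm}\label{moll}
Let $(\sigma,f)$ be a pair from Lemma~\ref{conf}. There are smooth functions $u_j\le C$ that satisfy~\eqref{curv} for $\sigma$ and have $\|u_j-f\|\to0$.
\end{lm}

\begin{proof}
The function $f$ is bounded from above and satisfies the non-strict form of~\eqref{curv} as a distribution. Let $P_j$ be the heat operator of $\sigma$ at time $1/j$. Put $\rho=e^{2P_jf}$ and $F=P_j(e^{2f})-\rho+1/j$. Then $F>0$ by Jensen's Inequality, and $F\to0$ in $L^2$. For $u_j=P_jf+v(F,\rho)$ we have
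$$\Delta_\sigma u_j+e^{2u_j}-\kappa\ge-P_j(e^{2f})+\Delta_\sigma v+\rho+2\rho v\ge1/j .$$
The remaining claims follow from~\eqref{corr}.
\end{proof}

\subsection{Stability}

\begin{lm}\label{stab}
Let regular $K_i$ converge to $K\in\mc K$, and let $\sigma_i$, $f_i$ and $f$ be as in Lemma~\ref{conf}. Let $f_i'\le C$ be smooth functions that satisfy~\eqref{curv} for $\sigma_i$ and have $\|f_i'-f\|\to0$. Then for large $i$ the metric $e^{2f_i'}\sigma_i$ is the dual metric of a regular set $K_i'$, and $K_i'\to K$.
\end{lm}

\begin{proof}
Let $b$ be an upper bound for all $f_i$ and $f_i'$. Put $\eta=f_i'-f_i$ and $\e_i=\|\eta\|$, so that $\e_i\to0$. Define
$$F=2e^{2b}\eta^2,\qquad\rho=e^{2f_i+2f_i'-2b},\qquad v=v(F,\rho).$$
By Jensen's Inequality $\int\rho\ge c$, so $\sup v+\|v\|\le C\e_i^2$. For $t\in[0,1]$ set
$$l_t=f_i+t\eta,\qquad q_t=l_t+t(1-t)v,\qquad h_t=e^{2q_t}\sigma_i .$$
We have $\rho\le e^{2l_t}$ and $(1-t)e^{2f_i}+te^{2f_i'}\le e^{2l_t}+t(1-t)F$. Hence
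$$\Delta_{\sigma_i}q_t+e^{2q_t}-\kappa>t(1-t)\big(-F+\Delta_{\sigma_i}v+2\rho v\big)\ge0,$$
so every $h_t$ has curvature $<1$. Also $q_t\le C$, and $\varphi=\dot q_t$ satisfies $\|\varphi\|+\|\dot\varphi\|\le C\e_i$.

Fix a small compact neighborhood $\mc U$ of $K$. For large $i$, Lemma~\ref{smooth} gives a smooth path of regular sets $L_t\in\mc U$ with $L_0=K_i$ and $\III_t=h_t$ on an initial interval. On this interval~\eqref{tr2} and the bound $q_t\le C$ give
$$\int_S|\psi|\,(\mu+dA^*)\le C\|\psi\|_{W^{1,1}(S,\sigma_i)} .$$
By H\"older's Inequality, $\|\varphi^2\|_{W^{1,1}}\le C\|\varphi\|^2$. We integrate Lemma~\ref{est} by parts in $t$. As long as the path stays in $\mc U$, we get
$$c\int_0^T|\dot L_t|^2dt\le-\Big[\int_S\varphi\,\mu\Big]_0^T+\int_0^T\!\!\int_S\big(\dot\varphi\,\mu+C\varphi^2(\mu+dA^*)\big)\,dt\le C\e_i .$$
Thus the path has length at most $C\sqrt{\e_i}$, with $C$ independent of $i$ and $T$. For large $i$ it stays in a compact subset of the interior of $\mc U$.

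It remains to see that the path reaches $t=1$. Suppose that it is defined on $[0,T)$. By Lemma~\ref{cont}, a limit point of $L_t$ as $t\to T$ has dual metric $h_T$. By Lemma~\ref{nec}, $h_T$ is large for $M$. Theorem~\ref{sch} and Lemma~\ref{smooth} give a smooth family of regular realizations of $h_t$ for $t$ near $T$. It agrees with $L_t$ for $t<T$ by the uniqueness in Theorem~\ref{sch}. The parametrizations agree too, since an isometry of $h_t$ isotopic to the identity is trivial. So the path extends to all of $[0,1]$. We take $K_i'=L_1$, which is within $C\sqrt{\e_i}$ of $K_i$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{mtr}]
\emph{Surjectivity.} Let $d\in\mc D$. By Lemma~\ref{approx} and Theorem~\ref{sch}, there are regular $K_i$ with $d(K_i)\to d$. By Lemma~\ref{proper}, a subsequence converges to some $K\in\mc K$. By Lemma~\ref{cont}, $d(K)=d$.

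\emph{Injectivity.} Given $d\in\mc D$, take the pair $(\sigma,f)$ from Lemma~\ref{conf} and the functions $u_j$ from Lemma~\ref{moll}. Let $K$ be any element of $\mc K$ with $d(K)=d$. We claim that for large $j$ the metric $e^{2u_j}\sigma$ has a regular realization $R_j$, and that $R_j\to K$. The sets $R_j$ do not depend on $K$, so the claim implies injectivity.

Take regular $K_i\to K$ with dual metrics $e^{2f_i}\sigma_i$, and a compact neighborhood $\mc U$ of $K$. For fixed $j$ and large $i$ the function $u_j$ satisfies~\eqref{curv} for $\sigma_i$. If $j$ is large enough, then for all large $i$ the metric $e^{2u_j}\sigma_i$ has a regular realization $R_{j,i}\in\mc U$. Otherwise a diagonal sequence would contradict Lemma~\ref{stab}.

Fix such a $j$ and let $i\to\infty$. A limit point of $R_{j,i}$ has dual metric $e^{2u_j}\sigma$, which is therefore large for $M$. Theorem~\ref{sch} provides $R_j$. By Lemma~\ref{smooth} and the uniqueness of regular realizations, $R_{j,i}\to R_j$. Hence $R_j\in\mc U$, and the claim follows.

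\emph{Continuity of the inverse.} Let $d(K_i)\to d(K)$, and fix a metric on $\mc K$. Choose regular $K_i'$ within $1/i$ of $K_i$ such that $d(K_i')$ is within $1/i$ of $d(K_i)$. By Lemma~\ref{proper}, every subsequence of $K_i'$ has a limit point. By Lemma~\ref{cont} and injectivity, this point is $K$. Thus $K_i\to K$.
\end{proof}

\subsection{Convex bodies}\label{ballsec}

\begin{proof}[Proof of Theorem~\ref{ball}]
Let $M$ be the 3-ball and $\mc K$ the space of convex bodies in $\H^3$. There is no parameter $s$, and uniqueness is understood up to isometry. Theorem~\ref{sch} holds in this case, and the parametrized boundary is unique up to isometry~\cite{Sch96}.

The dual surface of any non-empty compact convex set is a uniformly space-like graph over the whole sphere. So Lemma~\ref{planes} is not needed, and Lemma~\ref{cont} holds even if the limit has empty interior. We take $\kappa=1$, let $\sigma$ be the round metric, and normalize the uniformizing maps at three points. The proof of Theorem~\ref{mtr} then applies with three changes.

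\emph{Lemma~\ref{est}.} The map~\eqref{Y} now has the Killing fields as its kernel. Moving $K_t$ by a smooth family of isometries adds an arbitrary Killing field to $Y$. Solving an ordinary differential equation in the isometry group, we make $Y$ orthogonal to the Killing fields in $L^2(M')$ for all $t$. Here $M'$ is a fixed ball inside the bodies. The estimate holds for the normalized path, which is the path we use in Lemma~\ref{stab}.

\emph{Lemma~\ref{smooth}.} In genus zero the linearization of~\eqref{gc} is injective with cokernel of dimension six~\cite[Theorem C.1.10]{MS}. A pair $(h_t,A)$ defines a Lorentzian connection on the bundle $\R n\oplus TS\oplus\R x$. The defect in~\eqref{gc} is its curvature $\Omega$, a 2-form with values in the stabilizer of $n$ in $\mathfrak{so}(3,1)$. Trivialize the bundle by the initial flat connection. The linearized curvature is exact, so it has zero integral. The stabilizers of the points of the dual surface span $\mathfrak{so}(3,1)$. Hence we can choose six stabilizer-valued forms $\omega_k$ whose integrals form a basis, and they span a complement to the image of the linearization.

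The Implicit Function Theorem gives smooth families $A_t$ and $\lambda(t)\in\R^6$ with $\lambda(0)=0$ and $\Omega=\sum\lambda_k\omega_k$. Sweep out the sphere by based loops, starting and ending with the constant loop. The holonomy is trivial at both ends. By the formula for the variation of holonomy, the integral of $\Omega$, transported to the base point along the loops, is $O(|\lambda|^2)$. This integral also equals $\sum\lambda_k\int\omega_k+o(|\lambda|)$ as $t\to0$. So $\lambda=0$ for small $t$, and $A_t$ defines the required surfaces.

\emph{Lemma~\ref{proper}.} Steps 1 and 2 bound the diameters. So, up to isometries, a subsequence of $K_i$ converges to a compact convex set $K$ with dual metric $d$. Suppose that $K$ lies in a plane. Then its dual surface is the spherical suspension of its dual curve in the de Sitter plane. This curve has length $2\pi+\mathrm{area}(K)\ge2\pi$. Two opposite meridians form a closed geodesic of length $2\pi$, contrary to the hypothesis on $d$. Hence $K$ has non-empty interior.
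\end{proof}

\end{document}
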